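# Dispersion of the Minimizer and the Complexity of Derivative-Free Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many function values is a gradient worth? Finite differences show that $O(n)$ values suffice in $\mathbb R^n$. We prove that in smooth convex optimization this factor cannot be avoided, even with randomness and exact arithmetic. Minimizing a quadratic of condition number $\kappa\ge2$ to relative error $\epsilon\le1/2$ takes
$$\Theta\big(n\cdot\min\{n,\ \sqrt\kappa\log(1/\epsilon)\}\big)$$
evaluations. The lower bound allows arbitrary adaptive linear measurements of the coefficients. We also show that solving a positive definite system of condition number $O(n^2)$ to inverse polynomial accuracy takes exactly $n(n+1)/2$ measurements. The proofs establish dispersion, in the spirit of Rademacher and Vempala, on sections of the positive semidefinite cone.

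## 1. Introduction

A basic question in optimization is how much is lost when derivatives are unavailable. The natural test case is a quadratic
$$f(x)=\tfrac12x^TAx-b\cdot x,\qquad \mu I\preceq A\preceq LI,\qquad \kappa=L/\mu .$$
Let $f^*$ be its minimum. A point $\hat x$ has *relative error* $\epsilon$ if $f(\hat x)-f^*\le\epsilon\,(f(0)-f^*)$. With gradients, the answer is classical.

**Theorem 1** ([12, 13]). *For $\kappa\ge 2$ and $\epsilon\le 1/2$, the number of gradients that a deterministic algorithm needs to reach relative error $\epsilon$ is of order $\min\{n,\sqrt\kappa\log(1/\epsilon)\}$.*

With function values alone, finite differences multiply this by $n$. Nesterov and Spokoiny [14] obtained the same overhead for general smooth convex functions by moving in random directions. For arbitrary convex functions, about $n^2$ values suffice, up to logarithmic factors [11, 15].

Must the two factors really be multiplied? An algorithm might use a small part of each gradient, or build a model of the Hessian as it goes. Counting bits does not rule this out, since each answer is an exact real number. To our knowledge the question was open for randomized algorithms. Here we show that the product is necessary, up to a constant factor, for all $\kappa\ge2$ and $\epsilon\le1/2$ (Theorem 2).

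Earlier lower bounds for derivative-free optimization mostly rely on noise or on random objectives [7, 9]. For exact values, Kerger [10] proved a nearly quadratic bound for deterministic algorithms on nonsmooth functions. Vempala [17] proved $\Omega(n^2/\log^2n)$ for randomized linear optimization with a membership oracle. We also recall two 2026 preprints whose statements we have not rechecked. One extends Kerger's bound to randomized algorithms. The other obtains the product form for smooth functions, but only for deterministic algorithms and only up to about $n^{4/3}$ queries.

Our input distribution is a Wishart matrix. Braverman, Hazan, Simchowitz and Woodworth [3] used such matrices to bound the number of matrix-vector products needed for regression; see also [5], and [1] for quantum algorithms. Their argument uses the fact that a Wishart matrix leaves a smaller Wishart matrix after each product. Scalar queries destroy this structure.

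We follow instead the general outline of Rademacher and Vempala [16], which they developed for volume computation. After few queries, the inputs consistent with the answers form a large region, and they show that the quantity to be computed remains *dispersed* there. For the length of a vector, they do so by decomposing the region into cones.

In our setting the region is a section of the positive semidefinite cone. An argument using integration by parts shows that a large section has enough mass near singular matrices. If the minimizer were nearly constant on the section, the null vectors of those matrices would be nearly orthogonal to $b$. This cannot happen on many sections, because the null vectors and $b$ are independent.

## 2. Results

### 2.1 Complexity lower bounds

A *linear query* returns the exact value of $\operatorname{tr}(MA)+c\cdot b$, for a matrix $M$ and a vector $c$ chosen by the algorithm. Function values, directional derivatives and entries of $A$ are all linear queries. The *complexity* of an algorithm is the largest number of queries it makes. It knows $\mu$ and $L$, and its computation is unrestricted. Throughout, $n$ exceeds a large absolute constant.

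**Theorem 2** (quadratics). *Let $\kappa\ge2$ and $0<\epsilon\le1/2$. Suppose a randomized algorithm making linear queries achieves relative error $\epsilon$, with probability at least $2/3$, on every quadratic with $\mu I\preceq A\preceq LI$. Then its complexity is*
$$\Omega\big(n\cdot\min\{n,\sqrt\kappa\log(1/\epsilon)\}\big).$$

This is tight. Central differences give the gradient of a quadratic exactly from $2n$ values, and the conjugate gradient method then attains the bound. On the whole class of smooth strongly convex functions, the term $n\sqrt\kappa\log(1/\epsilon)$ matches the algorithm of [14].

Without strong convexity, the rate $n/\sqrt\epsilon$ of [14] is optimal until it reaches $n^2$.

**Theorem 3** (smooth convex functions). *Let $0<\epsilon\le1/8$. Consider convex quadratics with $\|A\|\le L$ and a minimizer $x^*$. A randomized algorithm making linear queries has complexity $\Omega(n\cdot\min\{n,\epsilon^{-1/2}\})$ if it meets either of these guarantees:*

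a. *$f(\hat x)-f^*\le\epsilon L|x^*|^2$ with probability at least $2/3$;*

b. *given any $R\ge|x^*|$, $f(\hat x)-f^*\le\epsilon LR^2$ with probability at least $1-1/n$.*

At the top of the range we find the exact complexity. Put $N=n(n+1)/2$.

**Theorem 4** (linear systems). *Fix a unit vector $b$, known to the algorithm. Suppose that for every positive definite $A$ of condition number at most $160n^2$, a randomized algorithm making linear queries returns $\hat x$ with*
$$|A\hat x-b|\le10^{-6}n^{-7/2}$$
*with probability at least $2/3$. Then its complexity is at least $N$.*

Since $N$ function values determine $A$, not even one query can be saved over interpolation.

### 2.2 Dispersion of the minimizer

For an integer $\alpha\ge0$, let $p_\alpha$ be the probability density proportional to
$$\det(S)^\alpha e^{-\operatorname{tr}S}$$
on positive definite $n\times n$ matrices. The distribution $D_\alpha$ takes $A=S$ from $p_\alpha$ and an independent $b\sim N(0,I)$. The condition number is typically $O(1+n^2/\alpha^2)$, and $f(0)-f^*$ has mean $n/(2\alpha)$ when $\alpha\ge3$.

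**Lemma 5** (dispersion). *There are constants $\delta,C,\alpha_0>0$ with the following property. Let $\alpha_0\le\alpha\le100n$. For an input from $D_\alpha$, the output of any deterministic algorithm making at most $\delta n^2$ linear queries satisfies*
$$\Pr\big(f(\hat x)-f^*\le e^{-C\alpha}n/\alpha\big)<1/2 .$$

### 2.3 Sections of the cone

A *section* is an affine subspace of the symmetric matrices that contains a positive definite matrix. A *random point* of a section has density proportional to $p_\alpha$ there. The next theorem is our main geometric tool. It says that from most points of a large section, the boundary of the cone can be reached without losing much density.

**Theorem 6** (sections). *For every $\Lambda\ge1$ there are $\delta,K,\alpha_0>0$ such that the following holds for $n,\alpha\ge\alpha_0$. Put $z=K\alpha^2/n$. Let $S$ be a random point of a section of codimension at most $\delta n^2$, and suppose that*
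$$\mathbb E\|S\|^2\le\Lambda^2n^2,\qquad \mathbb E\operatorname{tr}S^{-1}\le\Lambda n/\alpha,\qquad \mathbb E\operatorname{tr}(S+zI)^{-1}\le\Lambda\sqrt{n/z}.\tag{1}$$
*Then there is a random matrix $H$, parallel to the section and independent of $S$, such that with probability at least $7/8$:*

a. *the ray $\{S-\rho H:\rho\ge0\}$ leaves the cone at a matrix $S_0$ whose kernel is spanned by a unit vector $u$ with $u^TSu\le2z$;*

b. *$p_\alpha\big(S_0+\theta(S-S_0)\big)\ge e^{-\alpha}\theta^\alpha p_\alpha(S)$ for all $0<\theta\le1$.*

## 3. Preliminaries

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. For a subspace $F\subseteq\mathbb R^n$, let $P_F$ be the orthogonal projection onto $F$. Let $\operatorname{Sym}(F)$ be the space of symmetric $M$ with $M=P_FMP_F$.

### 3.1 The query model and decision trees

Algorithms are assumed to be measurable. We use the easy direction of Yao's lemma: on a random input, some fixed choice of coins does at least as well as the randomized algorithm.

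We always reveal $b$ to the algorithm. A deterministic algorithm is then a decision tree whose nodes ask for linear functions of $S$. A *leaf* is the set of symmetric matrices consistent with a full sequence of answers. The output $\hat x$ is constant on each leaf.

**Lemma 7.** *Let $S$ have density $p_\alpha$. After $T$ queries, the leaf is almost surely a section of codimension at most $T$. Conditioned on $b$ and the answers, $S$ is a random point of that section.*

*Proof.* Use induction on $T$. Given the past, the next query is a fixed linear function. If it is constant on the current section, nothing changes. Otherwise, by Fubini's theorem, conditioning on its value restricts the density to a hyperplane of the section. ∎

### 3.2 Distributions and concentration properties

Put $d=n+2\alpha+1$. Then $p_\alpha$ is the density of $GG^T/2$, where $G$ is an $n\times d$ matrix with independent $N(0,1)$ entries. Write $\lambda_S$ for the least eigenvalue of $S$, and $u_S$ for a corresponding unit eigenvector. By orthogonal invariance, $\pm u_S$ is uniform on the sphere and independent of $\lambda_S$.

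**Lemma 8.** *Let $S$ have density $p_\alpha$.*

a. *With probability at least $1-2e^{-t^2/2}$, all singular values of $G$ are within $\sqrt n+t$ of $\sqrt d$.*

b. *For $\alpha\ge1$, $\Pr(\lambda_S\le s)\le(4ds/\alpha^2)^{\alpha+1}$. For $\alpha=0$, $\Pr(\lambda_S>s)=e^{-ns}$.*

c. *For $z>0$, $\mathbb E\operatorname{tr}(S+zI)^{-1}\le\sqrt{2n/z}$.*

*Proof.* Part (a) is from [6].

For (b), the bound of Chen and Dongarra [4], as stated in [8, Proposition A.3], gives
$$\Pr(\|G^\dagger\|>t)\le\Big(\frac{e\sqrt d}{(d-n+1)\,t}\Big)^{d-n+1}.$$
Take $t=(2s)^{-1/2}$ and use $d-n+1=2\alpha+2$. For $\alpha=0$, translating the cone by $sI$ multiplies the density by $e^{-ns}$.

For (c), the eigenvalues have joint density $q\propto\prod_{i<j}|\lambda_i-\lambda_j|\prod_i\lambda_i^\alpha e^{-\lambda_i}$. Put $r_i=1/(\lambda_i+z)$. Expanding the identity $\sum_i\int\partial_i(\lambda_ir_i\,q)=0$ gives
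$$z\,\mathbb E\sum_{i\le j}r_ir_j+\alpha\,\mathbb E\sum_ir_i=\mathbb E\sum_i\lambda_ir_i\le n .$$
Hence $\mathbb E(\sum_ir_i)^2\le2n/z$. ∎

The next lemma holds on every section.

**Lemma 9.** *Let $\alpha\ge3$, and let $S$ be a random point of a section parallel to the linear space $V$. Put $Y=\mathbb ES^{-1}$ and $\bar S=\mathbb ES$.*

a. *For $H\in V$, the variable $\sigma_H=\alpha\operatorname{tr}(S^{-1}H)-\operatorname{tr}H$ has mean zero, and*
$$\mathbb E\sigma_H^2=\alpha\,\mathbb E\|S^{-1/2}HS^{-1/2}\|_F^2 .$$

b. *$\dim V=\alpha\,\mathbb E\operatorname{tr}\big(S^{-1}(\bar S-S)\big)$.*

c. *For every vector $v$, $\operatorname{var}(v^TS^{-1}v)\le(v^TYv)^2/(\alpha-1)$. For every $M\succeq0$, $\mathbb E(\operatorname{tr}MS^{-1})^2\le2(\operatorname{tr}MY)^2$.*

*Proof.* Extended by zero, $p_\alpha$ is twice continuously differentiable and decays exponentially. So integration by parts on the section has no boundary terms.

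Part (a) follows from $\int\partial_Hp_\alpha=\int\partial_H^2p_\alpha=0$, since $\sigma_H=\partial_H\log p_\alpha$.

For (b), the vector field $(S-\bar S)p_\alpha$ has divergence
$$\big(\dim V+\operatorname{tr}[(S-\bar S)(\alpha S^{-1}-I)]\big)\,p_\alpha ,$$
and this integrates to zero. This step resembles a decomposition into cones with apex $\bar S$.

For (c), assume $|v|=1$. The function
$$\phi(S)=1/(v^TS^{-1}v)=\min\{x^TSx:x\cdot v=1\}$$
is concave. Also $\det S=\phi(S)\det S'$, where $S'$ is the compression of $S$ to $v^\perp$.

Let $m$ be the measure with density $\det(S')^\alpha e^{-\operatorname{tr}S}$ on the positive definite part of the section. It is finite and logconcave. By Prékopa's theorem, $g(s)=m(\phi>s)$ is logconcave.

Borell [2] proved that for an integrable logconcave $g$, the function $k\mapsto\Gamma(k)^{-1}\int_0^\infty s^{k-1}g(s)\,ds$ is logconcave for $k\ge1$. Thus, with $M_k=\int\phi^k\,dm$, the sequence $M_k/k!$ is logconcave. Therefore
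$$\frac{\mathbb E\phi^{-2}}{(\mathbb E\phi^{-1})^2}=\frac{M_{\alpha-2}M_\alpha}{M_{\alpha-1}^2}\le\frac\alpha{\alpha-1}.$$
This is the first claim. For the second, write $M$ as a sum of matrices $vv^T$ and use the triangle inequality in $L^2$. ∎

Applied to the whole space, part (a) shows that $\mathbb ES^{-1}=I/\alpha$ under $p_\alpha$.

## 4. Lower bound for linear systems

We prove Theorem 4 first, since it shows the method in its simplest form. Draw $S$ from $p_0$, and put $\epsilon=10^{-6}n^{-7/2}$. By Lemma 8, with probability at least $9/10$ the spectrum of $S$ lies in $[1/(20n),8n]$. So it is enough to show that a deterministic algorithm making fewer than $N$ queries achieves $|S\hat x-b|\le\epsilon$ with probability at most $3/20$.

Once $\hat x$ is fixed, make further queries until the leaf is a line. Choose its direction $H$ so that $\|H\|=1$ and $\operatorname{tr}H\ge0$. Then $H$ has a positive eigenvalue. So the part of the line inside the cone has the form $S(\rho)=S_0+\rho H$ with $\rho\ge0$ and $S_0$ singular.

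The conditional density of $\rho$ is nonincreasing. Moreover,
$$\rho=\|S(\rho)-S_0\|\le\max\{\|S(\rho)\|,\|S_0\|\}\le\operatorname{tr}S(\rho).$$
The values of $\rho$ with $|S(\rho)\hat x-b|\le\epsilon$ and $\operatorname{tr}S(\rho)\le20N$ therefore form an interval $[\rho_1,\rho_2]$ with $\rho_2\le20N$. Call the line *heavy* if this interval has conditional probability at least $1/20$.

On a heavy line, monotonicity of the density gives
$$\frac{\rho_2-\rho_1}{\rho_2}\ge\frac1{20},\qquad \Pr(\rho\le s\mid\text{line})\ge\frac{s}{400N}\quad\text{for }s\le\rho_2 .$$
The residual is affine in $\rho$, so the first inequality yields $|S_0\hat x-b|\le40\epsilon$. If $s$ is small enough and $\rho\le s$, then $\lambda_S\le s$ and
$$|u_S\cdot b|\le|S\hat x-b|+s|\hat x|\le60\epsilon .$$

A uniform unit vector $u$ satisfies $\Pr(|u\cdot b|\le t)\le t\sqrt n$. By Fatou's lemma and Lemma 8(b),
$$\frac{\Pr(\text{heavy})}{400N}\le\liminf_{s\to0}\frac1s\Pr\big(\lambda_S\le s,\ |u_S\cdot b|\le60\epsilon\big)\le60\,\epsilon\,n^{3/2}.$$
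Hence $\Pr(\text{heavy})\le1/20$.

Since $\mathbb E\operatorname{tr}S=N$, the trace exceeds $20N$ with probability at most $1/20$. Success with trace at most $20N$ on a line that is not heavy has probability at most $1/20$. The three terms add up to $3/20$. ∎

## 5. Complexity of derivative-free algorithms

For $\alpha>0$ the input is better conditioned, and nearly singular matrices are exponentially rare. An algorithm need not work on them at all. However, the residual $S\hat x-b$ is an affine function of $S$. Accuracy on the typical part of a line therefore constrains the rare part too. Theorem 6 supplies lines along which this extrapolation loses only a factor $e^{O(\alpha)}$.

*Proof of Lemma 5.* Under $p_\alpha$ we have

- $\mathbb E\|S\|^2=O(n^2)$, by Lemma 8(a) and $d\le202n$;
- $\mathbb E\operatorname{tr}S^{-1}=n/\alpha$;
- $\mathbb E\operatorname{tr}(S+zI)^{-1}\le\sqrt{2n/z}$ for every $z>0$.

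By Markov's inequality there is an absolute constant $\Lambda$ such that, for any fixed $z$, the leaf satisfies (1) with probability at least $13/16$. Take $\delta,K,\alpha_0$ and $z$ from Theorem 6 for this $\Lambda$.

Put $\xi=e^{-C\alpha}$, and suppose that $f(\hat x)-f^*\le\xi n/\alpha$ with probability at least $1/2$. On a leaf satisfying (1), draw $H$ as in Theorem 6. Call $S$ *good* if its leaf satisfies (1), both conclusions of Theorem 6 hold, and $f(\hat x)-f^*\le\xi n/\alpha$. Then
$$\Pr(\text{good})\ge\tfrac12-\tfrac3{16}-\tfrac18\ge\tfrac18 .$$

Condition on $b$, the leaf, $H$, and the line through $S$ in direction $H$. Call the line *heavy* if its good points have conditional probability at least $1/16$. The line is heavy with probability at least $1/16$.

Fix a heavy line. All its good points have the same $S_0$ and the same $\pm u$. Write the line as $S(\rho)=S_0+\rho H$. Let $\pi$ be the conditional density of $\rho$, let $J$ be the set of good values of $\rho$, and put $a=u^THu>0$. Theorem 6 says that for $\rho\in J$,
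$$a\rho\le2z,\qquad \pi(\theta\rho)\ge e^{-\alpha}\theta^\alpha\pi(\rho)\quad(0<\theta\le1).\tag{2}$$

*Claim 1: $|u\cdot b|\le\eta$, where $\eta=256\,e^{2\alpha}\sqrt{K\alpha\xi}$.*

Integrating (2) over $\theta$ gives $\rho\,\pi(\rho)\le(\alpha+1)e^\alpha\le e^{2\alpha}$ on $J$. Hence $\int_Jd\rho/\rho\ge e^{-2\alpha}/16$. So there are $\rho_1<\rho_2$ in $J$ with
$$\frac{\rho_2-\rho_1}{\rho_2}\ge\frac{e^{-2\alpha}}{64}.$$

Let $r=S(\rho)\hat x-b$. The function $\ell(\rho)=u\cdot r$ is affine, and $\ell(0)=-u\cdot b$. Since $r^TS^{-1}r=2(f(\hat x)-f^*)$, the Cauchy–Schwarz inequality gives, for $\rho\in J$,
$$\ell(\rho)^2\le(u^TSu)(r^TS^{-1}r)\le2z\cdot\frac{2\xi n}{\alpha}=4K\alpha\xi .$$
The claim now follows from
$$\ell(0)=\frac{\rho_2\ell(\rho_1)-\rho_1\ell(\rho_2)}{\rho_2-\rho_1}.$$

*Claim 2:*
$$\liminf_{s\to0}\ s^{-\alpha-1}\Pr\big(\lambda_S\le s,\ |u_S\cdot b|\le2\eta\ \big|\ \text{line}\big)\ge\frac{e^{-\alpha}}{16\,(2z)^{\alpha+1}}.$$

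The limit $\pi_0=\lim_{\rho\to0}\pi(\rho)/\rho^\alpha$ exists, because $\det S(\rho)$ is a polynomial vanishing at $0$. By (2), $\pi(\rho)\le e^\alpha\pi_0\rho^\alpha$ on $J$, and $J\subseteq(0,2z/a]$. Therefore
$$\frac1{16}\le e^\alpha\pi_0\frac{(2z/a)^{\alpha+1}}{\alpha+1}.$$

As $s\to0$, the event $\rho\le s/a$ has conditional probability $(1+o(1))\,\pi_0(s/a)^{\alpha+1}/(\alpha+1)$. On this event, $\lambda_S\le u^TSu\le s$. Since the kernel of $S_0$ is one-dimensional, $u_S$ tends to $\pm u$ as $\rho\to0$. So for small $s$, Claim 1 gives $|u_S\cdot b|\le2\eta$ on this event. This proves Claim 2.

Finally, we average over lines. Without conditioning, $u_S\cdot b$ is a standard Gaussian independent of $S$. Fatou's lemma and Lemma 8(b) give
$$\frac1{16}\cdot\frac{e^{-\alpha}}{16\,(2z)^{\alpha+1}}\le2\eta\Big(\frac{4d}{\alpha^2}\Big)^{\alpha+1}.$$
That is,
$$\eta\ge2^{-9}e^{-\alpha}(8Kd/n)^{-\alpha-1}.$$
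As $d\le202n$, the right side is $e^{-O(\alpha)}$. This contradicts the definition of $\eta$ when $C$ is large enough. ∎

Lemma 5 concerns one very small error. To reach that error we run the given algorithm repeatedly, as in iterative refinement.

*Proof of Theorem 2.* We may assume $\alpha_0$ is a large integer. Choose $\alpha$ as follows.

- If $\kappa\ge256$, let $\alpha=\max\{\alpha_0,\lceil16n/\sqrt\kappa\rceil\}$. Then $\alpha\le n$ and $d\le4n$. By Lemma 8, the spectrum of $S$ lies in $[\alpha^2/(32n),8n]$ with probability at least $19/20$.
- If $\kappa<256$, let $\alpha=100n$. By Lemma 8(a) with $t=\sqrt n$, the spectrum lies in a fixed interval with endpoint ratio at most $(16/12)^2<2$, with probability at least $19/20$.

In both cases the endpoint ratio is at most $\kappa$, and $\alpha=O(1+n/\sqrt\kappa)$. After rescaling the algorithm, we may assume the interval lies in $[\mu,L]$. By Markov's inequality, $f(0)-f^*\le10n/\alpha$ with probability at least $19/20$. Let $\mathcal E$ be the event that both the spectral bound and this bound hold. Then $\Pr(\mathcal E)\ge9/10$.

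Suppose the algorithm has complexity $T$. Start at $x=0$. In each round, run it on
$$y\mapsto f(x+y)-f(x).$$
This quadratic has coefficients $(A,\,b-Ax)$, so linear queries to it are linear queries to $(A,b)$. Evaluate $f$ at the proposed point, and move there if the value is lower.

On $\mathcal E$, no round increases the error. Given the past, each round multiplies the error by at most $\epsilon$ with probability at least $2/3$. Put
$$j=\Big\lceil\frac{C\alpha+3}{\log(1/\epsilon)}\Big\rceil .$$
The expected number of rounds needed for $j$ successes is at most $3j/2$. So after $6j$ rounds, the error is at most $10\epsilon^jn/\alpha\le e^{-C\alpha}n/\alpha$ with probability at least $3/4$.

The overall success probability is at least $\frac9{10}\cdot\frac34>\frac12$. Yao's lemma and Lemma 5 give $6j(T+1)>\delta n^2$. The theorem follows, since
$$j=O\Big(1+\frac{n}{\sqrt\kappa\log(1/\epsilon)}\Big).\qquad∎$$

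*Proof of Theorem 3.* Put $\kappa=1/(4\epsilon)\ge2$ and $\mu=L/\kappa$. If $A\succeq\mu I$, then $|x-x^*|^2\le2(f(x)-f^*)/\mu$ for every $x$.

Under guarantee (a), the algorithm thus achieves relative error $2\epsilon\kappa=1/2$, and Theorem 2 applies.

Under guarantee (b), use the distribution and the event $\mathcal E$ from the preceding proof. Put $\Delta_i=10\cdot2^{-i}n/\alpha$. In round $i=0,1,\dots$, run the algorithm twice around the current point with $R^2=2\Delta_i/\mu$, and keep the better answer. If the error was at most $\Delta_i$, it becomes at most $\epsilon LR^2=\Delta_{i+1}$, except with probability $n^{-2}$.

We need $j=O(\alpha)=O(n)$ rounds, and on $\mathcal E$ they all succeed with probability $1-O(1/n)$. Lemma 5 gives $2j(T+1)>\delta n^2$, where $j=O(1+n\sqrt\epsilon)$. ∎

## 6. Sections of the cone

It remains to prove Theorem 6. If every direction were available, we would take $H=vv^T$ for a Gaussian vector $v$. Then $S^{-1/2}HS^{-1/2}$ would have rank one, and only one factor of the determinant would change along the ray.

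On a section we must project $vv^T$. The danger is that the queries have fixed exactly those directions in which $S^{-1}$ is large. We first use Lemma 9(b) to find a large subspace on which $\mathbb ES^{-1}$ has its usual size. We then show that, within that subspace, the projection does little harm.

*Proof of Theorem 6.* Let the section be parallel to $V$, and put $Y=\mathbb ES^{-1}$ and $\omega=n/\alpha$. Implied constants depend only on $\Lambda$. Assume $\delta\le1/16$.

**Step 1: a subspace on which $Y$ is balanced.** Put $c_1=1/(32\Lambda)$. Let $U$ be spanned by the eigenvectors of $Y$ with eigenvalue below $c_1/\alpha$. We claim that $\dim U\le n/2$.

Otherwise $W=V\cap\operatorname{Sym}(U)$ has dimension at least $n^2/8-\delta n^2\ge n^2/16$. Let $\tilde S$ be the conditional mean of $S$ given the affine subspace $S+W$. Then $\tilde S-S\in W$, so
$$\operatorname{tr}\big(S^{-1}(\tilde S-S)\big)=\operatorname{tr}\big(P_US^{-1}P_U(\tilde S-S)\big)\le\|\tilde S\|\operatorname{tr}(P_US^{-1}).$$
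Apply Lemma 9(b) on each subspace $S+W$ and average. By the Cauchy–Schwarz and Jensen inequalities, (1) and Lemma 9(c),
$$\frac{n^2}{16}\le\alpha\,\big(\mathbb E\|S\|^2\big)^{1/2}\sqrt2\,\operatorname{tr}(P_UY)\le\sqrt2\,\Lambda c_1n^2<\frac{n^2}{16}.$$
This contradiction proves the claim.

By (1), at most $n/4$ eigenvalues of $Y$ exceed $4\Lambda/\alpha$. So the eigenvectors with eigenvalues in $[c_1/\alpha,\,4\Lambda/\alpha]$ span a subspace $F$ of dimension at least $n/4$.

**Step 2: the direction.** Let $v$ be a standard Gaussian vector in $F$, independent of $S$. Within $\operatorname{Sym}(F)$, let $\Pi$ be the orthogonal projection onto the orthogonal complement of $V\cap\operatorname{Sym}(F)$. Its rank is at most $\delta n^2$. Define
$$Z=\Pi(vv^T-P_F),\qquad H=vv^T-P_F-Z\in V,$$
and put
$$y=S^{-1/2}v,\qquad \hat H=S^{-1/2}HS^{-1/2},\qquad B=P_FS^{-1}P_F .$$
Let $P$ be the spectral projection of $S$ onto its eigenvalues above $z$. We prove four estimates.

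*(i) With $\beta=c_1/16$, we have $|y|^2\ge\beta\omega$ except with probability $O(1/n+1/\alpha)$.*

By Chebyshev's inequality, $|v|^2\ge n/8$ except with probability $O(1/n)$. In that case $v^TYv\ge c_1\omega/8$. By Lemma 9(c), $|y|^2=v^TS^{-1}v$ is at least half of $v^TYv$, except with probability $4/(\alpha-1)$.

*(ii) $\mathbb E\|\hat H-yy^T\|_F^2=O(\sqrt\delta+1/n+1/\alpha)\,\omega^2$.*

We have $\hat H-yy^T=-S^{-1/2}(P_F+Z)S^{-1/2}$. We bound the two terms separately.

The term with $P_F$ has squared norm $\|B\|_F^2$. Put $\Delta=B-\mathbb EB$. For a fixed $\Delta\in\operatorname{Sym}(F)$, we have $\mathbb E_v(v^T\Delta v)^2\ge2\|\Delta\|_F^2$. Hence Lemma 9(c) gives
$$2\,\mathbb E\|\Delta\|_F^2\le\mathbb E_v\operatorname{var}_S(v^TS^{-1}v)\le\frac{\mathbb E(v^TYv)^2}{\alpha-1}=O(\omega^2/\alpha).$$
Also $\|\mathbb EB\|_F^2=O(n/\alpha^2)=O(\omega^2/n)$.

For the term with $Z$, define the operator $Q(M)=\mathbb E[BMB]$ on $\operatorname{Sym}(F)$. The random matrix $vv^T-P_F$ has mean zero and covariance twice the identity on $\operatorname{Sym}(F)$. Therefore
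$$\mathbb E\|S^{-1/2}ZS^{-1/2}\|_F^2=2\operatorname{tr}(\Pi Q)\le2\sqrt\delta\,n\,\|Q\|_F .$$
The operator $Q$ is a restriction of $\mathbb E[B\otimes B]$. Let $B'$ be an independent copy of $B$. Using Lemma 9(c) twice, and $\|P_FYP_F\|\le4\Lambda/\alpha$,
$$\|Q\|_F^2\le\mathbb E(\operatorname{tr}BB')^2\le2\,\mathbb E(\operatorname{tr}YB')^2\le2\Big(\frac{4\Lambda}\alpha\Big)^2\mathbb E(\operatorname{tr}B')^2=O(n^2/\alpha^4).$$
So this term contributes $O(\sqrt\delta)\,\omega^2$, which proves (ii).

*(iii) $\mathbb E|Py|^2=O(K^{-1/2})\,\omega$.*

For $\lambda>z$ we have $1/\lambda\le2/(\lambda+z)$. So by (1),
$$\mathbb E|Py|^2\le\mathbb E\operatorname{tr}(PS^{-1})\le2\Lambda\sqrt{n/z}=2\Lambda\omega/\sqrt K .$$

*(iv) $\mathbb E\sigma_H^2=O(\alpha\omega^2)$.*

Lemma 9(c) gives $\mathbb E|y|^4\le2\,\mathbb E(v^TYv)^2=O(\omega^2)$. Together with (ii), this gives $\mathbb E\|\hat H\|_F^2=O(\omega^2)$. Now apply Lemma 9(a) for each fixed $v$.

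Take $\delta$ small, and $K$ and $\alpha_0$ large. By (i)–(iv) and Markov's inequality, with probability at least $7/8$ we have $y\ne0$ and
$$\|\hat H-yy^T\|_F\le\tfrac14|y|^2,\qquad|Py|\le\tfrac14|y|,\qquad|\sigma_H|\le\tfrac12\alpha|y|^2.\tag{3}$$

**Step 3: following the ray.** Assume (3), and let $h_1\ge\dots\ge h_n$ be the eigenvalues of $\hat H$. By the Hoffman–Wielandt inequality,
$$h_1\ge\tfrac34|y|^2,\qquad\sum_{j\ge2}(h_j/h_1)^2\le\tfrac19 .$$
So the ray leaves the cone at $S_0=S-H/h_1$. The kernel of $S_0$ is spanned by $S^{-1/2}w$, where $w$ is the top unit eigenvector of $\hat H$.

From $h_1w=(y\cdot w)y+(\hat H-yy^T)w$ and (3), we get $|Pw|\le2/3$. Hence $|S^{-1/2}w|^2\ge5/(9z)$. The unit kernel vector $u$ therefore satisfies
$$u^TSu=|S^{-1/2}w|^{-2}\le2z .$$
This proves (a).

For (b), put $t=1-\theta$, so that $S_0+\theta(S-S_0)=S-tH/h_1$. We use $\log(1-x)\ge-x-x^2$ for $|x|\le1/3$, and $\sigma_H=\alpha\sum_jh_j-\operatorname{tr}H$. Then
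$$\begin{aligned}
\log\frac{p_\alpha(S-tH/h_1)}{p_\alpha(S)}
&=\alpha\log\theta+\alpha\sum_{j\ge2}\log\Big(1-\frac{th_j}{h_1}\Big)+\frac{t\operatorname{tr}H}{h_1}\\
&\ge\alpha\log\theta+t\Big(\alpha-\frac{\sigma_H}{h_1}\Big)-\frac\alpha9 .
\end{aligned}$$
By (3), $\sigma_H\le\alpha h_1$. So the last line is at least $\alpha\log\theta-\alpha$, which proves (b). ∎

## 7. Discussion

The bounds apply to any oracle that linear queries can simulate. This includes comparisons of function values, coordinate and directional derivatives, and adaptive linear sketches of the Hessian.

A gradient amounts to $n$ linear queries, so Theorem 2 also implies the lower bound of Theorem 1 for randomized algorithms. Moreover, $n-1$ products with a symmetric matrix reveal at most $N-1$ independent linear functions of it. Under the hypotheses of Theorem 4, all $n$ products are therefore needed.

For quadratics, Theorem 2 determines the complexity up to a constant factor. For general smooth strongly convex functions it does so only while $\sqrt\kappa\log(1/\epsilon)=O(n)$. Beyond that point our bound stays at $n^2$, whereas the known upper bounds have further factors logarithmic in $n$, $\kappa$ and $1/\epsilon$. In Theorem 3(b), lowering the success probability to $2/3$ costs our argument a factor $\log n$.

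The proofs use the convexity of the leaves throughout. Suppose instead that two parties each hold a quadratic and exchange bits to minimize the sum. The leaves are then product sets, and they need not be convex. We do not know whether a comparable dispersion lemma holds in that model.

## References

1. B. Augustino, S. Chakrabarti, E. Fontana, D. Herman, J. L. Kim, G. Ozgul and N. Voronova. Near-optimal quantum lower bounds for convex optimization via Fourier rank. arXiv:2609.09035, 2026.
2. C. Borell. Complements of Lyapunov's inequality. *Math. Ann.* 205, 1973.
3. M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth. The gradient complexity of linear regression. *COLT*, 2020.
4. Z. Chen and J. Dongarra. Condition numbers of Gaussian random matrices. *SIAM J. Matrix Anal. Appl.* 27, 2005.
5. S. Chewi, J. de Dios Pont, J. Li, C. Lu and S. Narayanan. Query lower bounds for log-concave sampling. *J. ACM*, 2024.
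6. K. Davidson and S. Szarek. Local operator theory, random matrices and Banach spaces. *Handbook of the Geometry of Banach Spaces I*, 2001.
7. J. Duchi, M. Jordan, M. Wainwright and A. Wibisono. Optimal rates for zero-order convex optimization: the power of two function evaluations. *IEEE Trans. Inform. Theory* 61, 2015.
8. N. Halko, P.-G. Martinsson and J. Tropp. Finding structure with randomness. *SIAM Review* 53, 2011.
9. K. Jamieson, R. Nowak and B. Recht. Query complexity of derivative-free optimization. *NIPS*, 2012.
10. P. Kerger. Preprint on the oracle complexity of derivative-free convex optimization, 2026; discussed in [17].
11. Y. T. Lee, A. Sidford and S. Vempala. Efficient convex optimization with membership oracles. *COLT*, 2018.
12. A. Nemirovski. Information-based complexity of linear operator equations. *J. Complexity* 8, 1992.
13. A. Nemirovski and D. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.
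14. Yu. Nesterov and V. Spokoiny. Random gradient-free minimization of convex functions. *Found. Comput. Math.* 17, 2017.
15. V. Protasov. Algorithms for approximate calculation of the minimum of a convex function from its values. *Math. Notes* 59, 1996.
16. L. Rademacher and S. Vempala. Dispersion of mass and the complexity of randomized geometric algorithms. arXiv:cs/0608054, 2006.
17. S. Vempala. A nearly quadratic lower bound for linear optimization over convex bodies in the membership oracle model. arXiv:2609.30215, 2026.
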